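\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\B{\mathcal{B}}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\title{Perfect Simulation of Processes With Long Memory:\\ The Square-Root Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an aperiodic chain of infinite order on a finite alphabet can be simulated perfectly, as a finitary coding of an i.i.d.\ sequence, whenever the variations $r_n$ of the logarithm of its kernel are $o(n^{-1/2})$. More generally, it suffices that $\liminf (\log n)^{-1}\sum_{k\le n}r_k^2=0$. Earlier criteria based on the continuity rate alone stop at the order $1/n$, and we show that no scheme driven by an update rule can improve that exponent. The new rate is optimal: we construct a positive kernel with $r_n=O(n^{-1/2})$ that has several stationary laws, none of them a finitary coding. This example solves a problem of Berger, Conache, Johansson and \"Oberg.
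\end{abstract}

\section{Introduction}

Coupling from the past, due to Propp and Wilson~\cite{PW}, turns independent random variables into an exact sample of a stationary Markov chain. Comets, Fern\'andez and Ferrari~\cite{CFF} carried the idea over to chains of infinite order, whose next symbol depends on the whole past $x$ through a kernel $P(\cdot|x)$. Let $A_k^-=\inf_s\sum_a\inf_xP(a|xs)$, where $s$ ranges over the words of length $k$. Their algorithm terminates if
\begin{equation}\label{eq:cff}
\sum_{m\ge0}\prod_{k=0}^mA_k^-=\infty\;.
\end{equation}
This allows $1-A_k^-$ to be of order $1/k$, but not of order $k^{-\alpha}$ with $\alpha<1$.

Garivier~\cite{Gar} replaced regeneration by coalescence. His algorithm contains that of Propp and Wilson and converges for some kernels that violate~\eqref{eq:cff}, but \eqref{eq:cff} remains the general sufficient condition given there. Other authors relax~\eqref{eq:cff} by using additional structure: a Markov regime at short range~\cite{DP}, contexts and local continuity~\cite{Gallo,GG}, or sparse dependence on the past~\cite{DLL}. For continuous monotone kernels, Gallo and Takahashi~\cite{GT} proved that uniqueness of the stationary law is enough. To our knowledge, no criterion based on the continuity rate alone goes beyond the order $1/k$.

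Uniqueness is known in a much wider range. Let $r_n$ be the variation of $\log P$ over pasts with the same last $n$ symbols, and let $P$ be positive. Johansson and \"Oberg~\cite{JO} proved uniqueness when $\sum r_n^2<\infty$. With Pollicott~\cite{JOP}, they obtained uniqueness and the Bernoulli property when $r_n=o(n^{-1/2})$. The chain is then a function of an i.i.d.\ sequence, but that function may need infinitely many inputs to produce one symbol. Berger, Conache, Johansson and \"Oberg~\cite{BCJO} proved uniqueness when $\limsup\sqrt n\,r_n<2$. In the other direction, Berger, Hoffman and Sidoravicius~\cite{BHS} found, for each $p>2$, an example of non-uniqueness with $\sum r_n^p<\infty$. Whether non-uniqueness can occur with $r_n=O(n^{-1/2})$ is posed as an open problem in~\cite{BCJO}.

This paper determines the rate at which perfect simulation ceases to be possible. Theorem~\ref{th:main} gives a perfect simulation scheme when $r_n=o(n^{-1/2})$, and under a weaker averaged condition. It needs no monotonicity, and it covers all positive kernels satisfying~\eqref{eq:cff} as well as all ergodic Markov chains on a finite alphabet. Theorem~\ref{th:example} shows that $o$ cannot be replaced by $O$, even for uniqueness. Proposition~\ref{prop:norule} shows that the algorithms of~\cite{CFF,Gar} cannot reach this range, whichever update rule they use.

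Our scheme works in stages. Each stage reveals a fixed proportion of the symbols, in a way that is consistent with every past. Conditionally on what has been revealed, the process is again a chain of infinite order, with worse constants but the same rate, so the operation can be repeated. Several ingredients come from earlier work. The coupling of two pasts by blocks in Lemma~\ref{lem:scale} is adapted from~\cite{JOP}. Splitting off a finite-memory part of a kernel goes back to Kalikow~\cite{Kal}. Markers and local couplings of all boundary conditions are standard in finitary coding~\cite{KS,Spi}, and undetermined symbols are used in~\cite{DLL}. The example of Theorem~\ref{th:example} shares with~\cite{BHS} the idea of passing information down a hierarchy of scales through weak biases.

The scheme reads random variables on both sides of the window to be sampled, and we give no bound on its running time. It does not supersede the structural criteria above, which apply to some kernels with slower rates. We leave open whether perfect simulation is always possible when $r_n\le c/\sqrt n$ for a small constant $c$.

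Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:scheme} states the main theorem and the two propositions behind it. Section~\ref{sec:algo} describes the algorithm and proves that it is correct. Section~\ref{sec:block} constructs the coupling used at each stage, and Section~\ref{sec:examples} contains the two examples. The Appendix proves the technical statements.

\section{Notation and definitions}\label{sec:notation}

\subsection{Histories and partial words}
Let $G$ be a finite alphabet. A \emph{history} is a sequence $x=(\dots,x_{-2},x_{-1})$ of symbols, and $xw$ is the history obtained by appending the word $w$. We write $x\sim_nx'$ if $x$ and $x'$ have the same last $n$ symbols. We fix a constant history $o$ and set $x^{(n)}=o\,x_{-n}\cdots x_{-1}$.

A \emph{partial word} on a finite interval $I\subset\Z$ is an element $W$ of $(G\cup\{*\})^I$. It \emph{reveals} the sites $t$ with $W_t\ne*$. We denote by $[W]$ the set of words of $G^I$ that agree with $W$ at these sites.

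\subsection{Probability transition kernels}
A \emph{kernel} $P$ assigns to each history $x$ a distribution $P(\cdot|x)$ on $G$. It is \emph{positive} if $\inf P(a|x)>0$. A law on $G^\Z$ is \emph{compatible} with $P$ if $P$ is a version of the conditional law of each symbol given its past. The \emph{variations} of $P$ form the non-increasing sequence
\[r_n=\inf\big\{r\ge0:\ P(a|x)\le e^{r}P(a|x')\text{ for all $a$ and all }x\sim_nx'\big\}\;.\]
Our hypothesis is that, for some $n_0\ge1$,
\begin{equation}\label{eq:H}
r_{n_0}<\infty\qquad\text{and}\qquad\liminf_{n\to\infty}\frac1{\log n}\sum_{k=n_0}^nr_k^2=0\;.\tag{H}
\end{equation}
Then $r_n\to0$, so $P$ is continuous, and a stationary compatible law exists by compactness. Moreover, the support of $P(\cdot|x)$ depends only on the last $n_0$ symbols of $x$. The allowed transitions thus define a directed graph on $G^{n_0}$. We call $P$ \emph{aperiodic} if this graph has exactly one closed communicating class and that class has period one. Positive kernels are aperiodic.

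\subsection{Update rules and finitary codings}
Let $(U_t)_{t\in\Z}$ be independent and uniform on $[0,1[$. An \emph{update rule} is a measurable map $\phi$ such that $\phi(U_0,x)$ has law $P(\cdot|x)$ for every $x$. It drives a chain from any history by $X_t=\phi(U_t,\dots X_{t-2}X_{t-1})$. It \emph{coalesces} if, almost surely, there is a time $t<0$ such that the chains started at $t$ from all histories have the same symbol at time $0$.

A stationary law is a \emph{finitary coding} if it is the law of a shift-equivariant function $X$ of $(U_t)$ with the following property: almost surely there is an $n$ such that $U_{-n},\dots,U_n$ determine $X_0$, and this event can be recognized from $U_{-n},\dots,U_n$. This is what we mean by perfect simulation; see~\cite{GT,CGT}. A coalescing update rule is a special case.

\subsection{Divergences}
For distributions $p,q$ on a finite set, let $\chi^2(p\|q)=\sum(p-q)^2/q$ and
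\[D(p\|q)=\log\big(1+\chi^2(p\|q)\big)=\log\sum p^2/q\;.\]
Here $0/0=0$, and both quantities are infinite unless $p\ll q$. We use four elementary facts.
\begin{itemize}
\item[(D1)] $p(B)^2\le e^{D(p\|q)}q(B)$ for every set $B$, by Cauchy--Schwarz.
\item[(D2)] If $p$ and $q$ are built in successive steps, then $D(p\|q)$ is at most the sum over the steps of the largest divergence between their conditional laws given a common beginning.
\item[(D3)] If $a,a'$ are measures with masses $Z,Z'>0$, then $\chi^2(a/Z\,\|\,a'/Z')\le Z'Z^{-2}\sum(a-a')^2/a'$. Indeed, the left side is $(Z'/Z)^2$ times the variance of $a/a'$ under $a'/Z'$.
\item[(D4)] If $\chi^2(p\|q)\le c(e^s-1)$ with $c\ge1$, then $D(p\|q)\le cs$.
\end{itemize}

\section{Abstract description of the perfect simulation scheme}\label{sec:scheme}

\subsection{Convergence}
\begin{theo}\label{th:main}
Let $P$ satisfy~\eqref{eq:H}. The following assertions are equivalent:
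\begin{itemize}
\item[(i)] $P$ is aperiodic;
\item[(ii)] $P$ has a unique stationary compatible law, and this law is a finitary coding.
\end{itemize}
\end{theo}

\begin{remark}
Condition~\eqref{eq:H} holds if $r_n=o(n^{-1/2})$, and in particular if $\sum r_n^2<\infty$, since $(r_n)$ is monotone. It also holds if $\sum_n\exp(-C\sum_{k\le n}r_k)=\infty$ for some $C>0$. In that case $\sum_{k\le n}r_k\le2C^{-1}\log n$ infinitely often, which gives first $r_n\to0$ and then~\eqref{eq:H}. If $P\ge\gamma>0$, then $r_k\le(1-A_k^-)/\gamma$, so \eqref{eq:cff} implies~\eqref{eq:H}.
\end{remark}

That (ii) implies (i) is easy. Each closed class carries a stationary compatible law, so there can be only one such class. If it is periodic, its law is not mixing, and hence is not a coding of an i.i.d.\ sequence. Sections~\ref{sec:scheme} to~\ref{sec:block} prove the converse.

\subsection{Admissible families of kernels}
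Revealing symbols destroys homogeneity in time, so we work with families $(P_t)_{t\in\Z}$ of kernels. For an interval $I$, let $P_I^x$ be the law of the word generated on $I$ by these kernels when the history before $I$ is $x$.

\begin{defi}
A \emph{type} consists of integers $m_0\ge n_0\ge1$, a number $\gamma\in\,]0,1]$, and a non-increasing sequence $(r_n)_{n\ge n_0}$ satisfying~\eqref{eq:H}. A family $(P_t)$ is \emph{admissible} of this type if:
\begin{itemize}
\item[(A1)] $P_t(a|x)\le e^{r_n}P_t(a|x')$ whenever $x\sim_nx'$ and $n\ge n_0$;
\item[(A2)] every non-zero $P_t(a|x)$ is at least $\gamma$;
\item[(A3)] for every interval $I$ of length $m_0$ and all $x,x'$, there are words $w,w'$ with the same last $n_0$ symbols such that $P_I^x(w)>0$ and $P_I^{x'}(w')>0$.
\end{itemize}
\end{defi}

If $P$ is aperiodic and satisfies~\eqref{eq:H}, the constant family $P_t=P$ is admissible. Property (A2) follows by comparing $x$ with $x^{(n_0)}$. Property (A3) holds because a vertex of the closed class can be reached from every vertex in any sufficiently large number of steps.

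We write $R(m,L)=\sum_{n=m}^{m+L-1}r_n^2$. The next two lemmas, proved in the Appendix, compare two histories. The first shows that only the squares of the variations matter.

\begin{lemma}\label{lem:basic}
For an admissible family, let $x\sim_mx'$ with $m\ge n_0$. Let $p=P_I^x$, $q=P_I^{x'}$ and $\sigma\ge R(m,|I|)^{1/2}$. Then
\begin{itemize}
\item[(a)] $D(p\|q)\le\sigma^2$;
\item[(b)] $p\{p>e^sq\}\le\exp\big(-s^2/(4\sigma^2)\big)$ for $s\ge2\sigma^2>0$;
\item[(c)] $1-|p-q|_{TV}\ge\exp(-\sigma-\sigma^2)$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:scale}
Fix a type and $\delta,\varepsilon>0$. There are arbitrarily large integers $\ell$ such that:
\begin{itemize}
\item[(a)] for every integer $1\le m\le\ell^{10}$,
\[\sum_{n=\ell}^{m\ell}r_n^2\le\varepsilon\log_2(2m)\qquad\text{and}\qquad\ell\,r_{m\ell}^2\le\varepsilon m^{-1/2}\;;\]
\item[(b)] for every admissible family of this type, every interval $I$ of length $2\ell$ and all $x,x'$, the laws of the last $\ell$ symbols under $P_I^x$ and $P_I^{x'}$ are within $\delta$ in total variation.
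\end{itemize}
\end{lemma}

\subsection{Revealing a fixed proportion of the symbols}
The main step couples all histories at once. It is essential that the constants $\kappa$ and $1/32$ below do not depend on the type. All our constructions commute with translations.

\begin{prop}\label{prop:block}
There is a universal constant $\kappa>0$ such that every type admits an integer $N\ge m_0$ and a set $S\subset\{0,\dots,N-1\}$, with $|S|\ge\kappa N$, having the following property. For every admissible family of this type and every interval $I$ of length $N$, there is a random partial word $W$ on $I$, whose law is determined by $(P_t)_{t\in I}$, such that:
\begin{itemize}
\item[(a)] for every $x$, we have $P_I^x=\E\,\pi_W^x$ for some distributions $\pi_W^x$ carried by $[W]$;
\item[(b)] each site of $\min I+S$ is revealed with probability at least $1/32$.
\end{itemize}
\end{prop}

This is proved in Section~\ref{sec:block}. At the cost of a factor $2$ in (b), the conditional laws can be chosen so as to form an admissible family again.

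\begin{prop}\label{prop:cond}
Fix a type, with $N$ and $S$ as above. There is a second type with the following property. Let $(P_t)$ be admissible of the first type and let $|I|=N$. There are a random variable $V$ with finitely many values and, for each value, a partial word $W(V)$ on $I$ and kernels $(P_t^V)_{t\in I}$, all determined by $(P_t)_{t\in I}$, such that:
\begin{itemize}
\item[(a)] the law $q_V^x$ generated on $I$ from $x$ by the kernels $P_t^V$ is carried by $[W(V)]$, and $\E\,q_V^x=P_I^x$;
\item[(b)] each site of $\min I+S$ is revealed with probability at least $1/64$;
\item[(c)] for any collection of intervals of length $N$ separated by at least $N$ sites, and any value of $V$ for each, replacing $P_t$ by $P_t^V$ on these intervals gives an admissible family of the second type.
\end{itemize}
\end{prop}

The deduction from Proposition~\ref{prop:block} is in the Appendix.

\section{The algorithm}\label{sec:algo}

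\subsection{Description of the algorithm}
Start from the family $P_t^{0}=P$. Iterating Proposition~\ref{prop:cond} gives a deterministic sequence of types. Let $N_k,S_k$ be the objects attached to the type of the family $(P^{k-1}_t)$. Split each $U_t$ into independent uniform variables $(U'_{k,t},U''_{k,t})_{k\ge1}$. Stage $k\ge1$ has three steps.
\begin{description}
\item[Step 1.] Call $t$ a \emph{marker} if $U'_{k,t}<1/(2N_k)$ and $U'_{k,s}\ge1/(2N_k)$ for all $t-2N_k<s<t$. The intervals $[t,t+N_k[$ starting at the markers are separated by at least $N_k$ sites.
\item[Step 2.] On each such interval, use $U''_{k,t}$ to draw the variable $V$ that Proposition~\ref{prop:cond} attaches to the family $(P_s^{k-1})$. Replace the kernels on these intervals as in part (c) of that proposition, and call the new family $(P_s^k)$.
\item[Step 3.] If $W(V)$ reveals a site $s$ that no earlier stage has revealed, set $X_s=W(V)_s$.
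\end{description}
By induction, the kernel $P_s^k$ and the outcome of stage $k$ at $s$ take finitely many values, and they are functions of the $U_t$ with $|t-s|\le3(N_1+\dots+N_k)$. To sample a finite window, one runs the stages on the finitely many sites needed until the whole window has been revealed.

\subsection{Correctness of the algorithm}
\noindent\textbf{Claim 1: every site is revealed almost surely.}\\
The markers of stage $k$ are independent of the earlier stages, and a site is a marker with probability at least $1/(6N_k)$. For a fixed site $s$, the events ``$s-i$ is a marker'', $i\in S_k$, are disjoint. Conditionally on the earlier stages, stage $k$ therefore reveals $s$ with probability at least $\kappa/384$. Thus $X$ is a finitary coding.

\bigskip\noindent\textbf{Claim 2: every stationary compatible law $\nu$ is the law of $X$.}\\
Fix $k$ and a finite set $F\subset\Z$, and condition on the markers of the stages $1,\dots,k$. Almost surely, these markers allow us to choose an interval $I\supset F$ that contains every marked interval of these stages that it meets. Draw a history $x$ from $\nu$ independently of everything else. Then generate a word $Y$ on $I$ from $x$ with the kernels $P_t^k$.

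Given the earlier stages, the variables $V$ of stage $k$ are independent. By Proposition~\ref{prop:cond}(a), averaging over them shows that, given $x$ and the stages up to $k-1$, the word $Y$ is generated by the kernels $P_t^{k-1}$. Repeating the argument gives the same statement for each stage $j\le k$. For $j=0$, it says that $Y_F$ has law $\nu_F$. For $j\ge1$, it implies that $Y_s=X_s$ at every site $s\in F$ first revealed at stage $j$. By the bound in Claim~1, the law of $X_F$ is within $|F|(1-\kappa/384)^k$ of $\nu_F$ in total variation. Now let $k\to\infty$.

\medskip
Since a stationary compatible law exists, the two claims prove Theorem~\ref{th:main}.

\section{Constructing the block coupling}\label{sec:block}
We now prove Proposition~\ref{prop:block}. The difficulty is that a long word that is likely after one history can be very unlikely after another. We first modify the chain so that some words are acceptable after every history, and then undo the modification one scale at a time.

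\subsection{Blocks and modified kernels}
Set $b_0=1$, $b_1=3$ and $b_{k+1}=b_k^2$ for $k\ge1$. Set also
\[p_k=2^{-k-8},\qquad\Gamma_0=4,\qquad\Gamma_{k+1}=10\,\Gamma_k/p_k^2\;.\]
Let $\ell\ge m_0$ be a large integer given by Lemma~\ref{lem:scale}, with $\delta=2^{-30}$ and a universal $\varepsilon$ to be fixed in Lemma~\ref{lem:bad}. Put $L_k=2\ell b_k$. Let $K$ be the least integer with $b_{K-1}\ge\ell^2$, so that $b_K\le\ell^8$.

A block of level $0$, or \emph{cell}, is an interval of length $2\ell$. Its second half is its \emph{core}. A block of level $k+1$ is an interval of length $L_{k+1}$, cut into intervals of length $L_k$. The first of these is its \emph{mixing zone}, the second is its \emph{buffer}, and the others are blocks of level $k$, called its \emph{children}. The cells of a block are its descendants of level $0$.

We take $N=L_K$ and let $S$ be the union of the cores of the cells of the block $[0,N[$ of level $K$. Then $|S|\ge\kappa N$, where
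\[\kappa=\frac12\prod_{k\ge0}(1-2b_k/b_{k+1})>0\;.\]

Let $C$ be a cell and $x$ the history before it. For $k\ge1$, define
\[Q_k^x=P_C^{x^{(\ell b_{k-1})}},\qquad M_k^x=\frac{\max(P_C^x,\;c_kQ_k^x)}{Z_k^x}\;.\]
Here $c_1=1/4$, $c_{k+1}=e^{p_k}c_k\le1/2$, and $Z_k^x\in[1,2]$ is the normalizing constant. So $M_k$ is the true law with a floor given by a finite-memory approximation. By Lemma~\ref{lem:scale}(a), we have $2\ell r_{\ell b_{K-1}}\le2\sqrt\varepsilon\le\log2$ for small $\varepsilon$. Hence $P_C^x\ge Q_K^x/2$, and
\begin{equation}\label{eq:top}
M_K^x=P_C^x\;.
\end{equation}

To define $M_0^x$, let $\mu$ be the law of the core under $P_C^o$. Draw the core $y$ from $\mu$, and draw the first half of the cell from $Q_1^x$ conditioned on the core being $y$. If that event has probability zero, use a fixed word instead.

For a block $B$, let $M_{k,B}^x$ be the law generated on $B$ from $x$ by using $M_k$ on the cells of $B$ and the kernels $P_t$ at all other sites.

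\subsection{Bad words}
Let $0\le k<K$ and let $B$ be a block of level $k+1$. A word on $B$ is \emph{bad} if one of its cells, with content $w$, core $y$ and preceding history $z$, satisfies
\[\mu(y)>2\,Q_1^z(\text{core}=y)\quad\text{if }k=0,\qquad Q_k^z(w)>e^{p_k}Q_{k+1}^z(w)\quad\text{if }k\ge1\;.\]
These conditions involve only the last $\ell b_k$ symbols of $z$, and the buffer is longer than that. Hence \emph{the set $\B$ of bad words depends neither on the history before $B$ nor on the symbols in the mixing zone}.

Put $\Delta_k=\Gamma_kR(\ell,L_{k+1})$, $\theta_0=1/16$, and $\theta_k=1-p_k$ for $k\ge1$. The following estimates are proved in the Appendix.

\begin{lemma}\label{lem:bad}
If $\varepsilon$ is a sufficiently small universal constant, then for $0\le k<K$:
\begin{itemize}
\item[(a)] $\theta_kM_{k,B}^x\le M_{k+1,B}^x$ outside $\B$, for every $x$;
\item[(b)] $M_{k,B}^o(\B)\le p_k^3e^{-\Delta_k}/4$;
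\item[(c)] $D(M_{k+1,B}^x\|M_{k+1,B}^{x'})\le4R(m,L_{k+1})$ whenever $x\sim_mx'$ and $m\ge\ell$.
\end{itemize}
\end{lemma}

\subsection{The induction}
Let $\rho_0=1$, $\rho_1=1/16-p_0$ and $\rho_{k+1}=\rho_k-4p_k$ for $k\ge1$, so that $\rho_k\ge1/32$. For each $k\le K$ and each block $B$ of level $k$, we construct a random \emph{seed} $\omega$ with finitely many values, a partial word $W(\omega)$, and distributions $\pi_\omega^x$ carried by $[W(\omega)]$, such that:
\begin{itemize}
\item[(I1)] $\E\,\pi_\omega^x=M_{k,B}^x$ for every $x$;
\item[(I2)] $D(\pi_\omega^x\|\pi_\omega^{x'})\le\Gamma_kR(m,L_k)$ for every value of $\omega$, whenever $x\sim_mx'$ and $m\ge\ell$;
\item[(I3)] each site of each core is revealed with probability at least $\rho_k$.
\end{itemize}
By~\eqref{eq:top}, the case $k=K$ proves Proposition~\ref{prop:block}, with $W=W(\omega)$ and $\pi_W^x=\E[\pi_\omega^x\,|\,W]$.

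For $k=0$, the seed is the core $y\sim\mu$, which is revealed, and $\pi_y^x$ is $M_0^x$ conditioned on that core. This law depends only on the last $\ell$ symbols of $x$, so (I1)--(I3) hold. Now let $B$ be a block of level $k+1\le K$.

\bigskip\noindent\textbf{Concatenation.}
Let $\omega$ be the list of independent seeds of the children, and let $W(\omega)$ reveal what they reveal. Let $\pi_\omega^x$ use the kernels $P_t$ on the mixing zone and the buffer, and then the distributions attached to the successive children. By independence, $\E\,\pi_\omega^x=M_{k,B}^x$. By (I2), Lemma~\ref{lem:basic}(a) and (D2),
\begin{equation}\label{eq:concat}
D(\pi_\omega^x\|\pi_\omega^{x'})\le\Gamma_kR(m,L_{k+1})\qquad\text{if }x\sim_mx',\ m\ge\ell\;.
\end{equation}
The same bound holds for the laws of the rest of $B$ from any point of the mixing zone.

\bigskip\noindent\textbf{One history controls all the others.}
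We claim that, for every value of $\omega$ and every $x$,
\begin{equation}\label{eq:key}
\pi_\omega^x(\B)\le\delta^{b_k}+\big(e^{\Delta_k}\pi_\omega^o(\B)\big)^{1/2}\;.
\end{equation}
The mixing zone consists of $b_k$ intervals of length $2\ell$. On each of them in turn, use Lemma~\ref{lem:scale}(b) to couple the chains started from $x$ and from $o$. Stop as soon as their last $\ell$ symbols agree. All attempts fail with probability at most $\delta^{b_k}$.

After a success, the two conditional laws of the rest of $B$ have divergence at most $\Delta_k$, and $\B$ depends only on that part of $B$. By (D1), the conditional probability of $\B$ for the first chain is at most $e^{\Delta_k/2}$ times the square root of that for the second. Taking expectations and using Jensen's inequality gives~\eqref{eq:key}.

Call $\omega$ \emph{good} if $\pi_\omega^o(\B)\le p_k^2e^{-\Delta_k}/4$. By Lemma~\ref{lem:bad}(b) and Markov's inequality, $\omega$ is good with probability at least $1-p_k$. Since $\delta^{b_k}\le p_k/2$, a good seed satisfies $\pi_\omega^x(\B)\le p_k$ for \emph{every} $x$.

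\bigskip\noindent\textbf{The new seed.}
Toss an independent coin with success probability $\theta_k(1-p_k)^2$. Put $\tilde\omega=\omega$ if the coin succeeds and $\omega$ is good. Otherwise put $\tilde\omega=\dagger$, a new value that reveals nothing. A site of a core is then revealed with probability at least $(\rho_k-p_k)\theta_k(1-p_k)^2\ge\rho_{k+1}$. This is (I3).

For good $\omega$, let $\tilde\pi_\omega^x=\pi_\omega^x(\cdot\,|\,\B^c)$, and put $T^x=\E\big[\mathbf 1_{\tilde\omega\ne\dagger}\,\tilde\pi_{\tilde\omega}^x\big]$. By Lemma~\ref{lem:bad}(a),
\[T^x\le\theta_k(1-p_k)\,\mathbf 1_{\B^c}\,M_{k,B}^x\le(1-p_k)M_{k+1,B}^x\;.\]
The mass of $T^x$ is the probability $s\le1-p_k$ that $\tilde\omega\ne\dagger$, which does not depend on $x$. Therefore
\[\tilde\pi_\dagger^x=\frac{M_{k+1,B}^x-T^x}{1-s}\]
is a distribution, and (I1) holds.

It remains to check (I2). Let $x\sim_mx'$ with $m\ge\ell$, and put $u=\exp\big(\Gamma_kR(m,L_{k+1})\big)-1$. For good $\omega$, \eqref{eq:concat} and (D3) give $\chi^2(\tilde\pi_\omega^x\|\tilde\pi_\omega^{x'})\le4u$. Write $M,T$ and $M',T'$ for the measures $M_{k+1,B}$ and $T$ at $x$ and at $x'$. Cauchy--Schwarz gives $\sum(T-T')^2/T'\le4u$, and Lemma~\ref{lem:bad}(c) gives $\chi^2(M\|M')\le u$. Since $M'-T'\ge p_kM'\ge p_kT'$ and $1-s\ge p_k$, (D3) yields
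\[\chi^2(\tilde\pi_\dagger^x\|\tilde\pi_\dagger^{x'})\le\frac2{p_k^2}\left(\sum\frac{(M-M')^2}{M'}+\sum\frac{(T-T')^2}{T'}\right)\le\frac{10\,u}{p_k^2}\;.\]
By (D4), this proves (I2) with $\Gamma_{k+1}=10\Gamma_k/p_k^2$, and the induction is complete.

\section{Examples}\label{sec:examples}

\subsection{A phase transition at the rate $n^{-1/2}$}
\begin{theo}\label{th:example}
There is a kernel on $\{-1,1\}$, with values in $[1/3,2/3]$ and with $r_n\le125/\sqrt n$ for all $n\ge1$, that has at least two stationary compatible laws. None of its stationary compatible laws is a finitary coding.
\end{theo}

Together with~\cite{BCJO}, this shows that the critical value of $\limsup\sqrt n\,r_n$ for uniqueness is finite, as conjectured there, and lies in $[2,125]$. We have not tried to optimize the constant.

\bigskip\noindent\textbf{The kernel.}
For $k\ge0$, let $\lambda_k=4^{-k-1}$ and $T_k=5184\cdot16^k$, and let $I_k(t)=[t-2T_k,\,t-T_k[$. We define functions $a_k(t)\in[-1,1]$ of the symbols before time $t$, by induction on $k$. Write $H_k=a_0+\dots+a_k$, with $H_{-1}=0$, and set
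\begin{align*}
\widehat H_k(t)&=\frac1{T_k}\sum_{u\in I_k(t)}\Big[H_{k-1}(u)+\frac1{\lambda_k}\Big(X_u-\sum_{j<k}\lambda_ja_j(u)\Big)\Big]\;,\\
a_k(t)&=\max\Big\{-1,\ \min\big\{1,\ \widehat H_k(t)-H_{k-1}(t)\big\}\Big\}\;.
\end{align*}
The kernel gives $X_t$ the conditional mean $\sum_{k\ge0}\lambda_ka_k(t)\in[-1/3,1/3]$. It is symmetric under a global change of sign.

Informally, level $k$ tries to keep the sum $H_k$ at its earlier value, and the higher levels push that value slightly. In the positive phase $H_k$ is of order $k$, while the noise at each level is of order one.

The function $a_k(t)$ depends on at most the last $2(T_0+\dots+T_k)\le3T_k$ symbols. For $3T_k\le n<3T_{k+1}$, it follows that
\[r_n\le3\sum_{j>k}\lambda_j=4^{-k-1}\le\sqrt{3T_0/n}\le125/\sqrt n\;.\]
For $n<3T_0$ the bound holds because $r_n\le\log2$.

\bigskip\noindent\textbf{Non-uniqueness.}
Fix $J$ and replace $a_k$ by the constant $1$ for all $k>J$. This gives a positive Markov kernel of finite order, and we work under its stationary law $\nu_J$. The variables $\xi_u=X_u-\sum_k\lambda_ka_k(u)$ are martingale differences. Hoeffding's lemma gives, for deterministic weights $w_u$ with finite support,
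\begin{equation}\label{eq:hoeff}
\E\exp\Big(\sum_uw_u\xi_u\Big)\le\exp\Big(\frac12\sum_uw_u^2\Big)\;.
\end{equation}
Put
\[y_k=k+1-H_k=\sum_{j\le k}(1-a_j)\in[0,2J+2],\qquad\zeta_k(t)=\frac1{T_k\lambda_k}\sum_{u\in I_k(t)}\xi_u\;.\]

For $k\le J$, the bracket in the definition of $\widehat H_k$ equals $H_k+\sum_{m\ge1}4^{-m}a_{k+m}+\xi_u/\lambda_k$, evaluated at $u$. We have $a_{k+1}/4\ge1/4-(1-a_{k+1})$, and the terms with $m\ge2$ sum to at least $-1/12$. Hence
\[\widehat H_k(t)\ge k+1+\frac16-\frac1{T_k}\sum_{u\in I_k(t)}y_{k+1}(u)+\zeta_k(t)\;.\]
By the definition of $a_k$, we also have $y_k\le\max\{y_{k-1},\,k+1-\widehat H_k\}$ for $k\le J$, while $y_{-1}=0$ and $y_{J+1}=y_J$. Iterating this in $k$ and using Jensen's inequality, we obtain for $k\le J+1$
\begin{equation}\label{eq:rec}
e^{18y_k(t)}\le1+e^{-3}\sum_{j\le\min(k,J)}e^{-18\zeta_j(t)}\,\frac1{T_j}\sum_{u\in I_j(t)}e^{18y_{j+1}(u)}\;.
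\end{equation}

Start from $k=0$ and substitute \eqref{eq:rec} into itself repeatedly. The term of order $n$ is a sum over sequences with $j_1=0$ and $0\le j_{i+1}\le j_i+1$, of which there are at most $4^n$. For each sequence, it is an average over times $t_0=t$ and $t_i\in I_{j_i}(t_{i-1})$ of
\[e^{-3n}\exp\Big(-18\sum_{i=1}^n\zeta_{j_i}(t_{i-1})\Big)\;.\]

Fix the levels and the times. \emph{Two of the windows $I_{j_i}(t_{i-1})$ with the same level are disjoint.} Indeed, if $j_i=j_{i'}=j$ and $i<i'$, then $t_{i'-1}\le t_i<t_{i-1}-T_j$, so $I_j(t_{i'-1})$ lies to the left of $I_j(t_{i-1})$. Write $\sum_i\zeta_{j_i}(t_{i-1})=\sum_uw_u\xi_u$. Each $w_u$ is then a sum of distinct terms of the sequence $1/(T_j\lambda_j)$, which is geometric with ratio $1/4$. So $w_u^2$ is at most twice the sum of the squares of these terms, and
\[\sum_uw_u^2\le2\sum_{i=1}^n\frac1{T_{j_i}\lambda_{j_i}^2}=\frac{2n}{18^2}\;.\]
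By~\eqref{eq:hoeff}, the term of order $n$ has expectation at most $(4e^{-2})^n$. The remainder after $n$ substitutions obeys the same bound times $e^{18(2J+2)}$, so it tends to zero. Therefore
\[\E\,e^{18y_0(t)}\le\frac1{1-4e^{-2}}<3,\qquad\text{and so}\qquad\E\,a_0(t)\ge\frac9{10}\;.\]

As $J\to\infty$, the modified kernels converge uniformly to the original one. A weak limit point $\nu_+$ of $(\nu_J)$ is thus stationary and compatible. It gives the local function $a_0$ a mean of at least $9/10$. Its image $\nu_-$ under the change of sign is compatible too, and gives $a_0$ a mean of at most $-9/10$.

\bigskip\noindent\textbf{Absence of a finitary coding.}
We use the large deviation obstruction of Marton and Shields~\cite{MS}; see also~\cite{GT,Steif}. Let $F_n^\pm$ be the event $\pm\frac1n\sum_{t=1}^na_0(t)\ge\frac12$. Markov's inequality gives $\nu_\pm(F_n^\pm)\ge4/5$. Two compatible laws give a word of length $m$ probabilities whose ratio is at most $\exp(\sum_{k<m}r_k)=e^{O(\sqrt m)}$. Hence every stationary compatible law gives both $F_n^+$ and $F_n^-$ probability at least $e^{-O(\sqrt n)}$.

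Under a finitary coding, $a_0(t)$ lies between two bounded functions of finitely many $U_s$ whose means differ by at most $1/10$. Hoeffding's inequality for finitely dependent sequences then makes one of the two events exponentially unlikely. This contradiction completes the proof of Theorem~\ref{th:example}.

\subsection{A kernel for which no update rule coalesces}
\begin{prop}\label{prop:norule}
For every $\alpha\in\,]1/2,1[$, there is a positive kernel on $\{0,1\}$ with $r_n=O(n^{-\alpha})$ for which no update rule coalesces.
\end{prop}

\noindent\textbf{Proof:} Let $n_j=16^j$, and for a small $\eta>0$ put
\[h_j(x)=\sum_{i=1}^{n_j}x_{-i}\,x_{i-2n_j-1}\bmod2,\qquad P(1|x)=\frac12+\eta\sum_{j\ge0}n_j^{-\alpha}h_j(x)\;.\]
Since $h_j$ depends on the last $2n_j$ symbols, $r_n=O(n^{-\alpha})$.

Let $x,x'$ differ in their last symbol. Append the same symbols $w_1,\dots,w_t$ to both, where $n\le t<2n$ and $n=n_j$. The two values of $h_i$ then agree for $i<j$. The difference between the two values of $h_j$ is a linear form in $w$ over $\Z/2\Z$, whose variable of lowest index is $w_{2t+1-2n}$. These $n$ forms are therefore linearly independent. Whenever the form is non-zero, the total variation distance $d_t$ between the two laws of the next symbol is at least $\frac23\eta n^{-\alpha}$, because the levels above $j$ contribute at most $\frac13\eta n^{-\alpha}$.

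Under any update rule, the two chains both produce $w_1\cdots w_{2n}$ with probability at most the product of the minima of their transition probabilities. This product equals $\tilde p(w)\prod_t(1-d_t)$, where $\tilde p$ is the law generated by the normalized minima. For small $\eta$, the density of $\tilde p$ with respect to the uniform law is at most $e^{n/16}$. Under the uniform law, fewer than $n/4$ of the forms are non-zero with probability at most $e^{-n/8}$. So the chains agree for $2n$ steps with probability at most
\[e^{-n/16}+\exp(-\eta n^{1-\alpha}/6)\;.\]

It follows that, after each disagreement, the conditional mean time to the next one is bounded by a constant $C$. By optional stopping, the expected number of disagreements in $T$ steps is at least $T/C-1$. If the rule coalesced, the probability of a disagreement after $t$ steps would tend to zero, and this number would be $o(T)$.\hfill$\square$

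\begin{thebibliography}{99}
\bibitem{BCJO} N.~Berger, D.~Conache, A.~Johansson and A.~\"Oberg. Doeblin measures: uniqueness and mixing properties. arXiv:2303.13891, 2023.
\bibitem{BHS} N.~Berger, C.~Hoffman and V.~Sidoravicius. Nonuniqueness for specifications in $\ell^{2+\epsilon}$. arXiv:math/0312344, 2003.
\bibitem{CGT} J.-R.~Chazottes, S.~Gallo and D.~Y.~Takahashi. Finitary coding and Gaussian concentration for random fields. arXiv:2602.14618, 2026.
\bibitem{CFF} F.~Comets, R.~Fern\'andez and P.~A.~Ferrari. Processes with long memory: regenerative construction and perfect simulation. \emph{Ann. Appl. Probab.} 12, 2002.
\bibitem{DLL} E.~De~Santis, K.~Laxa and E.~L\"ocherbach. A new look at perfect simulation for chains with infinite memory. arXiv:2510.24996, 2025.
\bibitem{DP} E.~De~Santis and M.~Piccioni. Backward coalescence times for perfect simulation of chains with infinite memory. \emph{J. Appl. Probab.} 49, 2012.
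\bibitem{Gallo} S.~Gallo. Chains with unbounded variable length memory: perfect simulation and a visible regeneration scheme. \emph{Adv. Appl. Probab.} 43, 2011.
\bibitem{GG} S.~Gallo and N.~L.~Garcia. Perfect simulation for locally continuous chains of infinite order. \emph{Stochastic Process. Appl.} 123, 2013.
\bibitem{GT} S.~Gallo and D.~Y.~Takahashi. Attractive regular stochastic chains: perfect simulation and phase transition. \emph{Ergodic Theory Dynam. Systems} 34, 2014.
\bibitem{Gar} A.~Garivier. Perfect simulation of processes with long memory: a ``coupling into and from the past'' algorithm. arXiv:1106.5971, 2011.
\bibitem{JO} A.~Johansson and A.~\"Oberg. Square summability of variations of $g$-functions and uniqueness of $g$-measures. \emph{Math. Res. Lett.} 10, 2003.
\bibitem{JOP} A.~Johansson, A.~\"Oberg and M.~Pollicott. Unique Bernoulli $g$-measures. \emph{J. Eur. Math. Soc.} 14, 2012.
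\bibitem{Kal} S.~Kalikow. Random Markov processes and uniform martingales. \emph{Israel J. Math.} 71, 1990.
\bibitem{KS} M.~Keane and M.~Smorodinsky. A class of finitary codes. \emph{Israel J. Math.} 26, 1977.
\bibitem{MS} K.~Marton and P.~C.~Shields. The positive-divergence and blowing-up properties. \emph{Israel J. Math.} 86, 1994.
\bibitem{PW} J.~G.~Propp and D.~B.~Wilson. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Structures Algorithms} 9, 1996.
\bibitem{Spi} Y.~Spinka. Finitary codings for spatial mixing Markov random fields. \emph{Ann. Probab.} 48, 2020.
\bibitem{Steif} J.~Steif. An elementary proof of Marton and Shields' obstruction to finitary coding. arXiv:2608.15179, 2026.
\end{thebibliography}

\section*{Appendix}

\subsection*{Proof of Lemma~\ref{lem:basic}}
Let $p',q'$ be the two conditional laws of one symbol, given a common word of length $i$, and let $r=r_{m+i}$. They have the same support, on which $z=\log(p'/q')$ satisfies $|z|\le r$. The function $\psi(\lambda)=\log\sum p'e^{\lambda z}$ vanishes at $-1$ and $0$, and $0\le\psi''\le r^2$. Hence $\psi(\lambda)\le\lambda(\lambda+1)r^2/2$ for $\lambda\ge0$. Moreover, under $p'$, the variable $z$ has mean in $[0,r^2/2]$ and variance at most $r^2$.

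Let $\Lambda=\log(p/q)$. Successive conditioning gives
\[\sum p\,e^{\lambda\Lambda}\le\exp\big(\lambda(\lambda+1)\sigma^2/2\big)\qquad\text{for }\lambda\ge0\;.\]
Taking $\lambda=1$ proves (a). Markov's inequality with $\lambda=s/(2\sigma^2)\ge1$ proves (b).

Under $p$, the variable $\Lambda$ is a martingale of variance at most $\sigma^2$ plus a drift of at most $\sigma^2/2$. So $\sum p\Lambda^+\le\sigma+\sigma^2$. Since $1-|p-q|_{TV}=\sum p\,e^{-\Lambda^+}$, Jensen's inequality proves (c).

\subsection*{Proof of Lemma~\ref{lem:scale}}
Fix $i_0$ with $2^{i_0}\ge n_0$. Put $s_i=R(2^i,2^i)$ for $i\ge i_0$, and $s_i=0$ otherwise. Let $\eta>0$ be small. By~\eqref{eq:H}, there are arbitrarily large $J$ with $\sum_{i\le30J}s_i\le\eta J/3$.

Consider the points $j\in[J,2J]$ that are the center of an integer interval, contained in $]-\infty,30J]$, on which $(s_i)$ has average greater than $\eta$. Choose one such interval for each, and extract a subfamily with the same union that covers each integer at most twice. This shows that there are at most $2J/3$ such points. Hence some $j\in[J,2J]$ satisfies
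\begin{equation}\label{eq:max}
\sum_{|i-j|\le h}s_i\le\eta(2h+1)\qquad\text{for }0\le h\le12j\;.
\end{equation}
We take $\ell=2^j$.

For (a), let $h=\lfloor\log_2m\rfloor$. By~\eqref{eq:max}, the sum in (a) is at most $\eta(2h+1)$. By monotonicity,
\[\frac{m\ell}2\,r_{m\ell}^2\le\sum_{m\ell/2\le n\le m\ell}r_n^2\le\eta(2h+3)\;.\]
Both bounds follow if $\eta/\varepsilon$ is small enough.

For (b), fix $h\ge1$ and couple the two chains as follows. By (A1)--(A3), an initial step of length $m_1=m_0+2^{i_0}$ makes the last $2^{i_0}$ symbols agree with probability at least $\gamma_1=\gamma^{2m_1}$. Then perform steps $i=i_0,\dots,j-h-1$. Step $i$ has length $2^i$ and, by Lemma~\ref{lem:basic}(c), doubles the agreement with probability at least $q_i=\exp(-\sqrt{s_i}-s_i)$. Using extra randomness, we declare success with probability exactly $\gamma_1$ or $q_i$. After any failure, we return to the initial step.

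By~\eqref{eq:max} and Cauchy--Schwarz, for small $\eta$ we have
\[\prod_{i'=i}^{j-1}q_{i'}\ge e^{-(\sqrt{3\eta}+3\eta)(j-i)}\ge2^{-(j-i)/2}\;.\]
So step $i$ is performed at most $2^{(j-i)/2}$ times on average. The expected time needed to complete all the steps is therefore at most
\[m_1\gamma_1^{-1}\sqrt\ell+\sum_{d>h}\ell\,2^{-d/2}\le m_1\gamma_1^{-1}\sqrt\ell+3\ell\,2^{-h/2}\;.\]

If the steps are completed within time $\ell$, the histories then agree on their last $2^{j-h}$ symbols, and we use a maximal coupling on the rest of $I$. By Lemma~\ref{lem:basic}(c) and~\eqref{eq:max}, it fails with probability at most $\sigma+\sigma^2$, where $\sigma^2=\eta(2h+1)$. The distance in (b) is thus at most
\[m_1\gamma_1^{-1}\ell^{-1/2}+3\cdot2^{-h/2}+\sigma+\sigma^2\;.\]
This is less than $\delta$ if we choose $h$ large, then $\eta$ small, then $J$ large.

\subsection*{Proof of Proposition~\ref{prop:cond}}
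Choose $m\ge n_0$ with $Nr_m\le1/4$, and write $\bar x=x^{(m)}$. The support $\Omega_x$ of $P_I^x$ depends only on the last $n_0$ symbols of $x$. Take $W$ and $\pi_W^x$ from Proposition~\ref{prop:block}, keeping only values of $W$ that have positive probability. The set $\Omega_x\cap[W]$ carries $\pi_W^{\bar x}$, so it is not empty. With $\eta=\gamma^N/4$, define
\[q_W^x=(1-\eta)\,\pi_W^{\bar x}+\eta\,\mathrm{Unif}\big(\Omega_x\cap[W]\big),\qquad q_\dagger^x=2P_I^x-\E\,q_W^x\;.\]
By (A2) and (A1), $\E\,q_W^x\le\frac54P_I^{\bar x}\le\frac53P_I^x$. Hence $q_\dagger^x$ is a distribution, with support $\Omega_x$, and $q_\dagger^x\ge P_I^x/3$.

Let $V=W$ or $V=\dagger$ according to a fair independent coin, where $\dagger$ reveals nothing. At the site $\min I+i$, write the history as $xu$ with $|u|=i$. Let $P_t^V(\cdot|xu)$ be the conditional law under $q_V^x$ of the symbol following $u$, or the uniform law if $u$ has probability zero. Parts (a) and (b) now hold, and we check (c).

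Let $x\sim_nx'$ with $n\ge m$. Then $q_W^x=q_W^{x'}$, and
\[|q_\dagger^x-q_\dagger^{x'}|=2|P_I^x-P_I^{x'}|\le6(e^{Nr_n}-1)\,q_\dagger^{x'}\le8Nr_n\,q_\dagger^{x'}\;.\]
So $q_V^x\le e^{8Nr_n}q_V^{x'}$ for every value of $V$. The new family therefore satisfies (A1) with
\[n_0'=N+m,\qquad r_n'=16N\,r_{n-N}\;,\]
and this sequence satisfies~\eqref{eq:H}. Property (A2) holds with $\gamma'=\eta|G|^{-N}$.

For (A3), recall that $N\ge m_0$. Within $2m_0+N$ steps of any time, there are thus $m_0$ consecutive sites at which the kernels are unchanged. Extend the two histories by arbitrary possible words up to that stretch, and use the old (A3) on it to make their last $n_0$ symbols agree. The supports of $P_t(\cdot|x)$ and of $q_V^x$ depend only on the last $n_0$ symbols of $x$. From then on, any continuation that is possible for one history is therefore possible for the other. This gives (A3) with $m_0'=2m_0+N+n_0'$.

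\subsection*{Proof of Lemma~\ref{lem:bad}}
By Lemma~\ref{lem:scale}(a), $\Delta_k\le\varepsilon\Gamma_k\log_2(6b_{k+1})$. For $k\ge1$, put
\[\sigma_k^2=2\varepsilon\,b_{k-1}^{-1/2},\qquad\beta_k=\exp\big(-p_k^2/(4\sigma_k^2)\big)\;.\]
The numbers $\Gamma_k$, $1/p_k$ and $\log b_{k+1}$ are $2^{O(k^2)}$, whereas $b_{k-1}$ grows doubly exponentially. So there is a universal $\varepsilon\le1/9$ such that $\Delta_0\le1$ and, for $1\le k<K$,
\begin{equation}\label{eq:eps}
2\sigma_k^2\le p_k,\qquad12\,b_{k+1}\,e^{\Delta_k}\sqrt{\beta_k}\le p_k^3\;.
\end{equation}

\emph{Parts (a) and (b) for $k=0$.} The block has a single cell. If that cell is not bad, then $M_0^z\le2Q_1^z\le16M_1^z$ at its content, which gives (a). By Lemma~\ref{lem:scale}(b), for every $z$, the set of cores $y$ with $\mu(y)>2Q_1^z(\text{core}=y)$ has $\mu$-measure at most $2\delta$. Since $2\delta\le p_0^3e^{-1}/4$, this gives (b).

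\emph{Parts (a) and (b) for $k\ge1$.} The laws $P_C^z$, $Q_k^z$ and $Q_{k+1}^z$ come from histories with the same last $\ell b_{k-1}$ symbols. By Lemma~\ref{lem:scale}(a), Lemma~\ref{lem:basic} applies to any two of them with $\sigma=\sigma_k$. In particular,
\[Z_{k+1}^z-1\le Q_{k+1}^z\{Q_{k+1}^z>2P_C^z\}\le\beta_k\;.\]
At the content of a cell that is not bad, we therefore have
\[M_k^z\le\max(P_C^z,c_kQ_k^z)\le\max(P_C^z,c_{k+1}Q_{k+1}^z)\le(1+\beta_k)M_{k+1}^z\;.\]
There are at most $b_{k+1}$ cells, and $(1+\beta_k)^{-b_{k+1}}\ge1-p_k$ by~\eqref{eq:eps}. This gives (a).

For every $z$, the cell is bad with probability at most $\beta_k$ under $Q_k^z$, by Lemma~\ref{lem:basic}(b). By (D1), it is bad with probability at most $2\sqrt{\beta_k}$ under $P_C^z$. Since $M_k^z\le P_C^z+Q_k^z$, we get $M_{k,B}^o(\B)\le3b_{k+1}\sqrt{\beta_k}$, and (b) follows from~\eqref{eq:eps}.

\emph{Part (c).} Consider a cell preceded by histories $z\sim_nz'$ with $n\ge\ell$. Let $a=\max(P_C^z,c_{k+1}Q_{k+1}^z)$, and define $a'$ likewise from $z'$. The truncations of $z$ and $z'$ also agree on their last $n$ symbols. Hence Lemma~\ref{lem:basic}(a) gives
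\[\sum\frac{(a-a')^2}{a'}\le\chi^2(P_C^z\|P_C^{z'})+\chi^2(Q_{k+1}^z\|Q_{k+1}^{z'})\le2\big(e^{R(n,2\ell)}-1\big)\;.\]
By (D3) and (D4), $D(M_{k+1}^z\|M_{k+1}^{z'})\le4R(n,2\ell)$. Lemma~\ref{lem:basic}(a) handles the sites outside the cells, and (D2) completes the proof.

\end{document}
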